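\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbf R}}
\newcommand{\Rn}{{\R^n}}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cP}{{\mathcal P}}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Spherical symmetry without convexity]{Minimum energy states for interacting particles: spherical symmetry without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ground states of particles interacting through the potential $|x|^\al/\al-|x|^\bt/\bt$ on $\Rn$ are known to be spherically symmetric when the energy is convex, that is for $2\le\al\le4$ and $\bt\le2$ apart from one corner, and for $\al$ close to that range. We prove that every ground state is spherically symmetric for all $n\ge2$ and all $-n<\bt<\al<2$. This settles the question of symmetry in the whole region $\al\le4$. The theorem extends to compactly supported local minimizers and allows an arbitrary convex internal energy. In particular, it excludes symmetry breaking in the density-constrained flocking model for $0<\al<2$, whatever the mass. The proof sums the second variation of the energy over the conformal flows of a family of concentric spheres, and compares the result with the effect of a small rotation. We deduce that for $\al<2$ the minimizer is unique up to translation if $\bt\le4-n$, and for every $\bt$ in dimensions two and three. For $n=3$ and $1<\bt<\al<2$ we determine exactly when it is a spherical shell.
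\end{abstract}

\maketitle

\noindent\emph{Keywords: attractive-repulsive power-law interaction, spherical symmetry, unique energy minimizer, nonconvex energy, second variation, conformal vector field, spherical shell, flocking}

\noindent\emph{MSC2020 Classification: Primary 49Q10. Secondary 31B15, 35B06, 35Q70, 70F45}

\section{Introduction}

Particles distributed according to a Borel probability measure $\mu\in\cP(\Rn)$, and interacting in pairs through a potential $W$, have the energy
\begin{equation}\label{energy}
\cE(\mu)=\frac12\iint_{\Rn\times\Rn}W(x-y)\,d\mu(x)\,d\mu(y).
\end{equation}
We study its minimizers in dimensions $n\ge2$ for the power laws
\begin{equation}\label{potential}
W=W_\al-W_\bt,\qquad W_\ga(x):=|x|^\ga/\ga,\qquad -n<\bt<\al .
\end{equation}
As usual $W_0(x):=\log|x|$, and $W(0):=+\infty$ if $\bt\le0$. These potentials repel at distances less than one and attract at larger distances. They are a standard model for swarming and self-assembly \cite{BCLR,KSUB}.

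The potential is radial, so the first thing to ask of a minimizer is whether it is radial too. The answer depends on the exponents. For $\bt=2$, Davies, Lim and McCann showed that the minimizer is the uniform measure on a sphere if $2<\al<4$ \cite{DLM1}, but sits on the vertices of a regular simplex if $\al>4$ \cite{DLM2}. For $\bt>2$ minimizers have finite support \cite{CFP}. Further examples of symmetry breaking, for other potentials, were built by Shu \cite{ShuBreak}.

Proofs of symmetry have relied on convexity. Lopes \cite{Lopes} observed that $\cE$ is strictly convex, once the center of mass is fixed, when $2\le\al\le4$ and $\bt<0$. His argument extends to singular measures and to all $\bt\le2$, except at $(\al,\bt)=(4,2)$ \cite{CS,DLM1,FM}. In that range the minimizer is unique, hence symmetric, and it can often be identified from the Euler--Lagrange equation. Frank and Matzke \cite{FM} determined in this way when it is a spherical shell.

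For $\al<2$ convexity fails. This regime contains every power-law attraction weaker than a spring, and in particular those which decay with distance, such as gravity in $\R^3$. Rearrangement does not help either, since it increases the repulsive energy. The closest earlier result is due to Shu \cite[Theorem 1.1]{ShuExt}. For each $\bt<2$ he finds some $\al_-(\bt)<2$ such that the minimizer is unique when $\al_-(\bt)<\al<2$, by showing that convexity survives on a ball large enough to hold all minimizers. He has a similar result for $\al$ slightly above $4$. The question of symmetry also arises when the density is constrained by an upper bound, as in the flocking model of Burchard, Choksi and Topaloglu \cite{BCT}. There symmetry is known in the convex range \cite{Lopes}, and for large mass if $\bt>1-n$ \cite{FL}. Frank \cite[Problem 4]{Frank} asks whether it can be broken.

We show that for $\al<2$ it cannot, in either model. The proof uses neither convexity of $\cE$ nor any quantitative bound on the support. We measure the asymmetry of $\mu$ at length scale $\tau^{-1/2}$ by a function $D(\tau)\ge0$, and test minimality in two ways. Mixing $\mu$ with a slightly rotated copy of itself, as in \cite{CS,DLM1}, shows that any asymmetry must lie mostly at long scales, where attraction dominates. The second test deforms each sphere about the center of mass by a M\"obius transformation. Summed over the $n$ possible directions, the second variation of the energy turns out to depend on $D$ alone, and it shows that the asymmetry must lie mostly at short scales. The two conclusions are compatible only if $D=0$. The idea of summing second variations over the conformal fields of a sphere comes from the instability theorems of Lawson and Simons \cite{LS} and Xin \cite{Xin}.

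\section{Results}

We first recall what is known about minimizers in general. Let $\cP_c(\Rn)$ be the set of compactly supported probability measures, and $B_R$ the open ball of radius $R$ about the origin. A measure is \emph{centered} if its center of mass is the origin.

\begin{proposition}[Existence and Euler--Lagrange conditions]\label{P:exist}
For $-n<\bt<\al$, the energy $\cE$ attains its minimum on $\cP(\Rn)$, and each minimizer $\mu$ has compact support. With $V:=W*\mu$ and $c:=2\cE(\mu)$,
\begin{equation}\label{EL}
V=c\ \ \mu\text{-a.e.},\qquad V\le c\ \text{ on }\spt\mu,\qquad V\ge c\ \text{ Lebesgue-a.e.}
\end{equation}
\end{proposition}

The first assertion is \cite[Theorem 1.4]{CCP}. The second is \cite[Theorem 4 and Proposition 1]{BCLR}.

Our main theorem allows for an internal energy. Given a convex lower semicontinuous $U:[0,\infty)\to(-\infty,+\infty]$ with $U(0)=0$, define on $\cP_c(\Rn)$
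\[
\cF_U(\mu):=\cE(\mu)+\int_\Rn U(f)\,dx\quad\text{if }d\mu=f\,dx,
\]
and $\cF_U(\mu):=+\infty$ if $\mu$ has no density. Let $d_p$ denote the $L^p$-Kantorovich--Rubinstein--Wasserstein distance.

\begin{theorem}[Minimizers are spherically symmetric]\label{T:main}
Let $n\ge2$ and $-n<\bt<\al<2$. Then every minimizer of $\cE$ on $\cP(\Rn)$ is spherically symmetric about its center of mass.

More generally, let $\cF=\cE$ or $\cF=\cF_U$, and let $1\le p<\infty$. The same conclusion holds for every $\mu\in\cP_c(\Rn)$ with $\cF(\mu)<\infty$ which minimizes $\cF$ on a $d_p$-neighbourhood of $\mu$ in $\cP_c(\Rn)$.
\end{theorem}

Together with earlier work, this decides the question of symmetry for all $\al\le4$.

\begin{corollary}[Symmetry versus symmetry breaking]\label{C:dichotomy}
Let $n\ge2$ and $-n<\bt<\al\le4$. All centered minimizers of $\cE$ are spherically symmetric if and only if $\bt\le2$ and $(\al,\bt)\ne(4,2)$.
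\end{corollary}

The restriction $\al\le4$ cannot be relaxed, since simplices minimize for $\bt=2$ and every $\al>4$ \cite{DLM2}. Next we answer Frank's question for subquadratic attraction. The bound $\kappa$ below plays the role of the inverse mass in \cite{BCT,Frank}.

\begin{corollary}[Flocks are spherically symmetric]\label{C:flock}
Let $n\ge2$, $-n<\bt<0<\al<2$ and $\kappa>0$. Every minimizer of $\cE$ among probability densities $f\le\kappa$ is spherically symmetric about its center of mass.
\end{corollary}

Symmetry is the main step towards uniqueness. By a \emph{spherical shell} we mean a translate of the uniform probability measure $\si_R$ on $\partial B_R$.

\begin{theorem}[Uniqueness and shape]\label{T:unique}
Let $n\ge2$ and $-n<\bt<\al<2$.
\begin{enumerate}
\item[(a)] If $\bt\le4-n$, then the minimizer of $\cE$ is unique up to translation, and its support is a closed ball.
\item[(b)] If $n=3$ and $\bt>1$, then the minimizer of $\cE$ is unique up to translation. It is a spherical shell if and only if
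\begin{equation}\label{threshold}
\Theta(\al)\ge\Theta(\bt),\qquad\text{where }\ \Theta(\ga):=\frac1\ga\Big(\frac{\ga+2}{2^{\ga+1}}-1\Big).
\end{equation}
\end{enumerate}
\end{theorem}

When $n\le3$ the two parts cover all $\bt<\al<2$. Adding the convex range gives:

\begin{corollary}[Uniqueness in the plane and in space]\label{C:23}
Let $n\in\{2,3\}$ and $-n<\bt<\al\le4$, with $\bt\le2$ and $(\al,\bt)\neq(4,2)$. Then $\cE$ has exactly one centered minimizer.
\end{corollary}

\begin{remark}[Stable shells need not minimize]
For $n=3$, the steady shell is stable under small radial displacements when $\al\bt>2$ \cite{BCLRN}, and for $2\le\al\le4$ this is also the threshold for minimality \cite{FM}. For $\al<2$ the two thresholds differ. At $(\al,\bt)=(\frac32,\frac75)$ we have $\al\bt>2$, but $\Theta(\al)\approx-0.25419$ is less than $\Theta(\bt)\approx-0.25416$.
\end{remark}

\begin{remark}[What remains open]
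For $n\ge4$ and $4-n<\bt<\al<2$ we prove symmetry but not uniqueness. Theorem \ref{T:main} does not cover $p=\infty$, because our competitors may exchange mass between components of the support.
\end{remark}

Section \ref{S:sym} proves Theorem \ref{T:main} and Corollaries \ref{C:dichotomy} and \ref{C:flock}. Sections \ref{S:ball} and \ref{S:three} prove the two parts of Theorem \ref{T:unique}. An appendix justifies the Gaussian and Fourier representations of the energy used throughout.

\section{Minimizers are spherically symmetric for $\bt<\al<2$}\label{S:sym}

From now on $n\ge2$ and $-n<\bt<\al<2$, unless stated otherwise. For $x,y\in\Rn$ write
\[
s:=|x-y|^2,\qquad u:=x\cdot y,\qquad \omega:=|x|^2|y|^2-u^2 .
\]
Note that $0\le\omega\le|x|^2s$. Define $w_\ga$ by $w_\ga(s)=W_\ga(x-y)$. For $\ga<2$ this function is a superposition of Gaussians:
\begin{equation}\label{gauss}
\begin{gathered}
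w_\ga(s)=w_\ga(1)+\int_0^\infty(e^{-\tau}-e^{-\tau s})\,m_\ga(\tau)\frac{d\tau}\tau,\\
m_\ga(\tau):=\frac{\tau^{-\ga/2}}{2\Gamma(1-\ga/2)} .
\end{gathered}
\end{equation}
Indeed, both sides agree at $s=1$ and have derivative $\frac12s^{\ga/2-1}$. Put $m:=m_\bt-m_\al$. Since $m_\bt/m_\al$ is a positive multiple of a positive power of $\tau$, there is $\tau_0>0$ with
\begin{equation}\label{sign}
m<0\ \text{ on }(0,\tau_0),\qquad m>0\ \text{ on }(\tau_0,\infty).
\end{equation}

For compactly supported signed measures $\eta,\rho$, let $\hat\rho(\xi):=\int e^{-i\xi\cdot x}d\rho(x)$ and $Q(\eta,\rho):=\iint W(x-y)\,d\eta(x)\,d\rho(y)$. Let also
\begin{equation}\label{q}
q_\tau(\eta,\rho):=\iint e^{-\tau s}d\eta\,d\rho=(4\pi\tau)^{-n/2}\int\hat\eta\,\overline{\hat\rho}\,e^{-|\xi|^2/4\tau}d\xi .
\end{equation}
We abbreviate $Q(\rho):=Q(\rho,\rho)$ and $q_\tau(\rho):=q_\tau(\rho,\rho)$. If $\mu,\nu\in\cP_c(\Rn)$ have finite energy, then Proposition \ref{P:rep} gives
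\begin{equation}\label{Qgauss}
Q(\mu-\nu)=\int_0^\infty q_\tau(\mu-\nu)\,m(\tau)\frac{d\tau}\tau ,
\end{equation}
and expanding the square gives
\begin{equation}\label{midpoint}
\cE\Big(\frac{\mu+\nu}2\Big)=\frac{\cE(\mu)+\cE(\nu)}2-\frac18Q(\mu-\nu).
\end{equation}

In the rest of this section $\mu$ is a centered local minimizer of $\cF$, as in Theorem \ref{T:main}. Thus $\iint u\,d\mu\,d\mu=0$ and $\iint|W_\bt(x-y)|\,d\mu\,d\mu<\infty$. All our competitors converge weakly to $\mu$ and have uniformly bounded supports, so they converge in $d_p$.

Both variations will be expressed through the operator
\[
\Lambda[\zeta](x,y):=4\omega\,\zeta'(s)+2(n-1)\,u\,\zeta(s),
\]
which acts on functions $\zeta$ of $s$. Applying it to a Gaussian, we define the \emph{asymmetry} of $\mu$ as
\begin{equation}\label{D}
D(\tau):=\iint\big(2(n-1)u-4\tau\omega\big)e^{-\tau s}\,d\mu(x)\,d\mu(y).
\end{equation}
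Since $\mu$ is centered, $D(\tau)=O(\tau)$ as $\tau\to0$.

\begin{lemma}[Rotations]\label{L:rot}
If $\mu$ is not spherically symmetric, then $D(\tau)>0$ for all $\tau>0$. Moreover $Dm$ is integrable, and
\begin{equation}\label{first}
\int_0^\infty D(\tau)\,m(\tau)\,d\tau\le0 .
\end{equation}
\end{lemma}

\begin{proof}
For $i<j$, let $R^{ij}_\theta$ be the rotation by $\theta$ in the $(x_i,x_j)$-plane. Let $L_{ij}=x_i\partial_j-x_j\partial_i$ be its generator, and $\rho^{ij}_\theta:=\mu-R^{ij}_\theta\mu$. The Gaussian weight in \eqref{q} is rotation invariant, so
\begin{equation}\label{rotbound}
\theta^{-2}q_\tau(\rho^{ij}_\theta)\le(4\pi\tau)^{-n/2}\int|L_{ij}\hat\mu|^2e^{-|\xi|^2/4\tau}d\xi ,
\end{equation}
and the left side converges to the right side as $\theta\to0$. On the other hand,
\[
q_\tau(\rho^{ij}_\theta)=\iint\Big(2e^{-\tau|x-y|^2}-e^{-\tau|R^{ij}_\theta x-y|^2}-e^{-\tau|R^{ij}_{-\theta}x-y|^2}\Big)d\mu\,d\mu .
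\]
Hence the same limit equals $-\iint L_{ij}^2e^{-\tau s}\,d\mu\,d\mu$, where $L_{ij}$ acts on $x$. Now $L_{ij}|x|^2=0$, $\sum_{i<j}(L_{ij}u)^2=\omega$ and $\sum_{i<j}L_{ij}^2u=-(n-1)u$. Therefore
\[
-\sum_{i<j}L_{ij}^2e^{-\tau s}=\big(2(n-1)\tau u-4\tau^2\omega\big)e^{-\tau s},
\]
so the right sides of \eqref{rotbound} add up to $\tau D(\tau)$. In particular $D\ge0$. If $D(\tau)=0$ for some $\tau$, then every $L_{ij}\hat\mu$ vanishes. As $n\ge2$, this makes $\hat\mu$ radial and $\mu$ spherically symmetric.

Next compare $\mu$ with $\frac12(\mu+R^{ij}_\theta\mu)$. The internal energy, if present, does not increase, because $U$ is convex. So \eqref{midpoint} and minimality give $Q(\rho^{ij}_\theta)\le0$ for small $\theta$. By \eqref{Qgauss},
\[
\int_0^\infty\sum_{i<j}\theta^{-2}q_\tau(\rho^{ij}_\theta)\,m(\tau)\frac{d\tau}\tau\le0 .
\]
On $(0,\tau_0)$ the integrand is dominated by $D|m|=O(\tau^{1-\al/2})$. On $(\tau_0,\infty)$ it is non-negative. Letting $\theta\to0$, dominated convergence and Fatou's lemma yield the remaining claims.
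\end{proof}

We turn to the second variation. For $1\le i\le n$ let
\[
v_i(x):=|x|^2e_i-x_i\,x .
\]
This field is tangent to every sphere about the origin, and generates M\"obius transformations of each of them. Its divergence is $-(n-1)x_i$. Let $\Phi^i_t$ be its flow and $J^i_t:=\det D\Phi^i_t$. For smooth $\varphi$,
\begin{equation}\label{T}
\begin{gathered}
\partial_t\big[(\varphi\circ\Phi^i_t)J^i_t\big]=\big((T_i\varphi)\circ\Phi^i_t\big)J^i_t,\\
T_i\varphi:=\nabla\cdot(\varphi v_i)=v_i\cdot\nabla\varphi-(n-1)x_i\varphi .
\end{gathered}
\end{equation}
The next identity is the heart of the proof. Superscripts show the variable on which $T_i$ acts.

\begin{lemma}[Trace identity]\label{L:trace}
We have $\sum_iT_i^21=0$. For $w\in C^2(0,\infty)$ and $x\ne y$,
\[
\sum_{i=1}^n(T^x_i+T^y_i)^2\,w(s)=\Lambda\big[sw'+(n-1)w\big].
\]
\end{lemma}

\begin{proof}
Let $X_i:=v_i(x)\cdot\nabla_x$ and $Y_i:=v_i(y)\cdot\nabla_y$. These annihilate $a:=|x|^2$ and $b:=|y|^2$. We may therefore treat $a$ and $b$ as constants, and regard $w(s)=w(a+b-2u)=:f(u)$ as a function of $u$. Put
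\[
A_i:=X_iu=ay_i-ux_i,\qquad B_i:=Y_iu=bx_i-uy_i .
\]
Then $x\cdot A=0$, $\ y\cdot A=x\cdot B=\omega$, $\ |A|^2=a\omega$ and $A\cdot B=-u\omega$. Also
\[
\sum_iX_ix_i=(n-1)a,\qquad\sum_iX_iA_i=-(n-1)au,
\]
and $\sum_iX_iB_i=(n-1)ab-\omega$.

In the expansion of $\sum_i(X_i-(n-1)x_i)^2f$, the two terms of order zero cancel, and $\sum_ix_iX_if=0$. This leaves
\[
\sum_i(T_i^x)^2f=\sum_iX_i^2f=a\big(\omega f''-(n-1)uf'\big).
\]
Taking $f=1$ proves the first claim. The same formula holds in the variable $y$, with $b$ in place of $a$. The mixed term is
\[
\sum_iT^x_iT^y_if=-u\omega f''+\big((n-1)ab-(2n-1)\omega\big)f'+(n-1)^2uf .
\]
Adding, and using $a+b=s+2u$ and $ab=\omega+u^2$, we find
\[
\sum_i(T^x_i+T^y_i)^2f=s\omega f''-\big((n-1)us+2n\omega\big)f'+2(n-1)^2uf .
\]
Since $f'=-2w'$ and $f''=4w''$, this equals
\[
4\omega\,(sw''+nw')+2(n-1)u\,\big(sw'+(n-1)w\big).\qedhere
\]
\end{proof}

\begin{lemma}[Conformal deformations]\label{L:conf}
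For $\ga\in\{\al,\bt\}$ the integral $I_\ga:=\int_0^\infty D(\tau)m_\ga(\tau)\,d\tau/\tau$ is finite, and
\begin{equation}\label{second}
\Big(n-1+\frac\bt2\Big)I_\bt\ \ge\ \Big(n-1+\frac\al2\Big)I_\al .
\end{equation}
\end{lemma}

\begin{proof}
For $(t,\la)$ near $(0,1)$, define a positive measure $\mu^i_{t,\la}$ by
\[
\int\varphi\,d\mu^i_{t,\la}:=\la^n\int\varphi\big(\la\Phi^i_t(x)\big)J^i_t(x)\,d\mu(x).
\]
If $\mu$ has density $f$, then $\mu^i_{t,\la}$ has density $f(\Phi^i_{-t}(x/\la))$. Its mass is $\la^nM_i(t)$, where $M_i(t):=\int J^i_t\,d\mu$. By \eqref{T}, the centering of $\mu$ and Lemma \ref{L:trace}, we have $M_i'(0)=0$ and $\sum_iM_i''(0)=0$. Hence the choice $\la_i(t):=M_i(t)^{-1/n}$ yields probability measures, and
\begin{equation}\label{lambda}
\la_i'(0)=0,\qquad\sum_i\la_i''(0)=0 .
\end{equation}

The value of $\cF$ at $\mu^i_{t,\la}$ is
\begin{align*}
F_i(t,\la):=\ &\frac{\la^{2n}}2\iint W\big(\la\Phi^i_t(x)-\la\Phi^i_t(y)\big)J^i_t(x)J^i_t(y)\,d\mu\,d\mu\\
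&+\la^n\int U(f)J^i_t\,dx,
\end{align*}
where the last term is omitted if $\cF=\cE$. The diagonal $x=y$ does not contribute: it is $\mu\otimes\mu$-null if $\bt\le0$, and $W(0)=0$ if $\bt>0$. Off the diagonal, $|\Phi^i_t(x)-\Phi^i_t(y)|^2$ is comparable to $s$, and its first two $t$-derivatives are $O(s)$, uniformly on $\spt\mu$. So the first integrand and its derivatives up to order two are $O(1+|W_\bt(x-y)|)$. Also $U(f)$ is integrable with compact support. Thus $F_i$ is $C^2$, and we may differentiate under the integrals.

Each function $t\mapsto F_i(t,\la_i(t))$ has a local minimum at $t=0$. We sum their second derivatives. Since $\partial_\la F_i(0,1)$ does not depend on $i$, \eqref{lambda} leaves only
\[
\sum_i\partial_t^2F_i(0,1)\ge0 .
\]
The internal energy contributes $\int U(f)\sum_iT_i^21\,dx=0$ to this sum. Lemma \ref{L:trace} now gives
\begin{equation}\label{traced}
\iint\Lambda[\zeta_\al-\zeta_\bt]\,d\mu\,d\mu\ge0,\qquad\zeta_\ga:=sw_\ga'+(n-1)w_\ga .
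\end{equation}
Here $\zeta_\ga=(n-1+\frac\ga2)w_\ga$, up to an additive constant when $\ga=0$. Constants do not matter, since $\iint u\,d\mu\,d\mu=0$. When $\bt>0$ the integrand is read as zero on the diagonal, in agreement with $\omega=0=w_\ga(0)$ there.

Finally, insert \eqref{gauss} into $\Lambda[w_\ga]$. Fubini's theorem applies, because the integrand of \eqref{gauss} has one sign for each $s$, and
\[
|u|\,|w_\ga(s)-w_\ga(1)|+\omega\,w_\ga'(s)=O\big(1+|W_\bt(x-y)|\big).
\]
The terms containing $w_\ga(1)$ and $e^{-\tau}$ integrate to zero. So $I_\ga$ is finite and $\iint\Lambda[w_\ga]\,d\mu\,d\mu=-I_\ga$. Thus \eqref{traced} is \eqref{second}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Proposition \ref{P:exist}, the first statement follows from the second. Suppose $\mu$ is not spherically symmetric. Then $D>0$, so $I_\al>0$. Since $0<n-1+\frac\bt2<n-1+\frac\al2$, inequality \eqref{second} forces $I_\bt>I_\al$. On the other hand, \eqref{sign} shows that $m(\tau)/\tau\le m(\tau)/\tau_0$ for all $\tau>0$. Therefore \eqref{first} gives
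\[
I_\bt-I_\al=\int_0^\infty D\,m\,\frac{d\tau}\tau\le\frac1{\tau_0}\int_0^\infty D\,m\,d\tau\le0,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:dichotomy}]
For $\al<2$ use Theorem \ref{T:main}. For $2\le\al\le4$ and $\bt\le2$ with $(\al,\bt)\ne(4,2)$, the centered minimizer is unique by convexity \cite{Lopes,CS,FM}, and hence symmetric. At $(4,2)$ the regular simplex is a minimizer \cite{DLM2}. If $\bt>2$, minimizers have finite support \cite{CFP}. They have negative energy, so they are not Dirac masses, and therefore are not symmetric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:flock}]
Minimizers exist and have compact support by \cite[\S4]{BCT}. Apply Theorem \ref{T:main} with $U=0$ on $[0,\kappa]$ and $U=+\infty$ on $(\kappa,\infty)$.
\end{proof}

\section{Minimizers fill a ball and are unique for $\bt\le4-n$}\label{S:ball}

We first show that the support of a minimizer has no gaps. Uniqueness then follows from a second comparison of long and short scales.

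We use two classical facts about the Riesz kernels $|x|^{a-n}$, $0<a<n$ \cite[Chapter I]{Landkof}. The \emph{composition formula} states that $|x|^{a-n}*|x|^{b-n}$ is a positive multiple of $|x|^{a+b-n}$ if $a+b<n$. The \emph{domination principle} \cite[Theorems 1.27 and 1.29]{Landkof} concerns $a\le2$ and positive measures $\mu,\nu$, where $\mu$ has finite energy for the kernel $|x|^{a-n}$. It states that if $|x|^{a-n}*\mu\le|x|^{a-n}*\nu$ holds $\mu$-a.e., then it holds everywhere. Positive constants denoted by $C$ may change from line to line.

\begin{lemma}[No gaps]\label{L:ball}
If $\bt\le4-n$, then the support of each centered minimizer $\mu$ of $\cE$ is a closed ball.
\end{lemma}

\begin{proof}
By Theorem \ref{T:main}, $\mu$ and $V=W*\mu$ are spherically symmetric. Let $R:=\max\{|x|:x\in\spt\mu\}$. We distinguish three cases, according to the position of the Newtonian exponent $2-n$.

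\smallskip\noindent\emph{Case 1: $\bt\le2-n\le\al$.}
Away from the origin,
\[
\Delta W=(\al+n-2)|x|^{\al-2}+(2-n-\bt)|x|^{\bt-2}>0 .
\]
Suppose $B_R\setminus\spt\mu$ has a component $\Omega$. Then $V$ is smooth and strictly subharmonic in $\Omega$. Let $x\in\Omega$ tend radially to a point $x^*\in\partial\Omega$. Eventually $x^*$ is a nearest point to $x$ in $\spt\mu$, so that $|x^*-y|\le2|x-y|$ for all $y\in\spt\mu$. Dominated convergence and \eqref{EL} give $V(x)\to V(x^*)\le c$. By the maximum principle $V<c$ in $\Omega$, contrary to \eqref{EL}.

\smallskip\noindent\emph{Case 2: $2-n<\bt\le4-n$.}
For $\ga\in\{\al,\bt\}$, the function $K_\ga:=\Delta W_\ga=(\ga+n-2)|x|^{\ga-2}$ is a positive multiple of a Riesz kernel. We have $K_\al\le\frac12K_\bt+C$, and by scaling $e^{t\Delta}K_\ga\le CK_\ga$ for all $t>0$. Fix a point $x$ with $V(x)=c$, and set
\[
A_\ga(t):=\frac{(e^{t\Delta}W_\ga-W_\ga)*\mu(x)}t=\frac1t\int_0^t(e^{t'\Delta}K_\ga)*\mu(x)\,dt' .
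\]
These numbers are finite. By \eqref{EL}, $e^{t\Delta}V(x)\ge V(x)$, so
\[
A_\bt(t)\le A_\al(t)\le\tfrac12A_\bt(t)+C .
\]
Thus $A_\bt(t)\le2C$, and Fatou's lemma gives $K_\bt*\mu(x)\le2C$. Dominated convergence as $t\to0$ then gives $K_\bt*\mu(x)\le K_\al*\mu(x)$. These bounds hold $\mu$-a.e., and they also show that $e^{t\Delta}V\to c$ holds $\mu$-a.e.

By the composition formula, $K_\al*\mu=K_\bt*\nu$, where $\nu$ has the positive density $C|x|^{\al-\bt-n}*\mu$. The kernel $K_\bt$ has order $a:=\bt+n-2\in(0,2]$, so the domination principle gives
\[
\Delta V=K_\bt*(\nu-\mu)\ge0\quad\text{on }\Rn .
\]
Hence $e^{t\Delta}V$ is radial and subharmonic, and so is a non-decreasing function of $|x|$. Letting $t\to0$ and using the lower semicontinuity of $V$, we get $V\le c$ on $B_R$. By \eqref{EL}, $V=c$ and $\Delta V=0$ a.e.\ on $B_R$.

Suppose now that there is a nonzero test function $\psi\ge0$ supported in $B_R\setminus\spt\mu$. Since $(-\Delta)^{a/2}\psi\le0$ outside $\spt\psi$,
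\[
0\ge\int\Delta V\,(-\Delta)^{a/2}\psi\,dx=C\int\psi\,d(\nu-\mu)>0 .
\]
This contradiction shows that $\spt\mu=\overline{B_R}$.

\smallskip\noindent\emph{Case 3: $\al<2-n$.}
Here we use moving planes in integral form, in the spirit of \cite{CLO}. Note that $0<n+\bt<2$. Let $P_t$ be the kernel of $\exp(-t(-\Delta)^{(n+\bt)/2})$. It is a radially decreasing probability density, and $-W_\bt=C\int_0^\infty P_t\,dt$. By the composition formula, $W_\al=W_\bt*k$ with $k=C|x|^{\al-\bt-n}$. Put $g:=k*\mu$ and $\bar P_t:=t^{-1}\int_0^tP_{t'}\,dt'$. Then $V=-W_\bt*(\mu-g)$, so wherever $V$ is finite,
\begin{equation}\label{semigroup}
V-P_t*V=Ct\,\bar P_t*(\mu-g).
\end{equation}

We claim that $\mu$ has a density. By \eqref{EL} and \eqref{semigroup}, at $\mu$-a.e.\ $x$ we have $\bar P_t*\mu(x)\le\bar P_t*g(x)<\infty$ for all $t>0$. If $\mu$ has a singular part, differentiation of measures provides such a point with
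\[
r^{-n}\mu(x+B_r)\to\infty,\qquad\int_{x+B_r}g=o\big(\mu(x+B_r)\big)\qquad\text{as }r\to0 .
\]
Then $\int_{x+B_r}g\le\frac12\mu(x+B_r)+C|B_r|$ for all $r>0$. As $\bar P_t$ is a superposition of indicators of balls, it follows that $\bar P_t*g(x)\le\frac12\bar P_t*\mu(x)+C$. So $\bar P_t*\mu(x)$ stays bounded as $t\to0$. This contradicts $r^{-n}\mu(x+B_r)\to\infty$. Hence $d\mu=f\,dx$.

For $h>0$ let $\Sigma_h:=\{x_1>h\}$, and let $x^h$ be the reflection of $x$ in $\partial\Sigma_h$. For a function $\varphi$ put $\varphi_h(x):=\varphi(x^h)-\varphi(x)$. If $K\ge0$ is radially decreasing and $x\in\Sigma_h$, then
\begin{equation}\label{odd}
(K*\varphi)_h(x)=K*\varphi_h(x)=\int_{\Sigma_h}\big(K(x-y)-K(x-y^h)\big)\varphi_h(y)\,dy,
\end{equation}
and the kernel on the right lies between $0$ and $K(x-y)$. The function $V$ increases with $|x|$ for $|x|>R+1$, and $g$ decreases for $|x|>R$. Since $|x|-2h\le|x^h|<|x|$ on $\Sigma_h$, the sets
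\[
A:=\Sigma_h\cap\big(\{V_h>0\}\cup\{f_h<0\}\big),\qquad N_h:=\Sigma_h\cap\{g_h<0\}
\]
are contained in the ball of radius $R+2+2h$.

By \eqref{EL}, and up to null sets, $f_h<0$ implies $V(x)=c\le V(x^h)$, while $V_h>0$ implies $f(x^h)=0$. Thus $V_h\ge0\ge f_h$ a.e.\ on $A$. By \eqref{odd},
\[
\int_AP_t*V_h\le\int_{\Sigma_h}(V_h)_+=\int_AV_h .
\]
Together with \eqref{semigroup} this gives $\int_A\bar P_t*(f_h-g_h)\ge0$. Letting $t\to0$, we get $\int_A(f_h-g_h)\ge0$. Applying \eqref{odd} to $g=k*f$, we conclude that
\[
\int_{\Sigma_h}(f_h)_-=-\int_Af_h\le\int_{N_h}(g_h)_-\le C|N_h|^{(\al-\bt)/n}\int_{\Sigma_h}(f_h)_- .
\]
So $f_h\ge0$ on $\Sigma_h$ whenever $|N_h|$ is small.

Let $H$ be the set of $h>0$ for which $f_h\ge0$ a.e.\ on $\Sigma_h$. It contains $[R,\infty)$ and is closed in $(0,\infty)$. If $h_0\in H$, then $f_{h_0}\not\equiv0$, because $\mu$ is centered. So $g_{h_0}>0$ on $\Sigma_{h_0}$ by \eqref{odd}. As $h\to h_0$ we have $g_h\to g_{h_0}$ in $L^1_{loc}$, whence $|N_h|\to0$. Therefore $H$ is also open, and $H=(0,\infty)$. This means that the radial function $f$ is non-increasing, so its support is a ball.
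\end{proof}

\begin{proof}[Proof of Theorem \ref{T:unique}(a)]
Let $\mu_0,\mu_1$ be centered minimizers, with potentials $V_0,V_1$, and put $\rho:=\mu_0-\mu_1$. By Lemma \ref{L:ball} we may assume that $\spt\mu_1\subseteq\spt\mu_0=\overline{B_R}$. Since $V_0\le c$ on this ball,
\[
Q(\rho)=2c-2\int V_0\,d\mu_1\ge0 .
\]
By \eqref{midpoint}, $Q(\rho)=0$ and $\frac12(\mu_0+\mu_1)$ is another minimizer with support $\overline{B_R}$. Applying \eqref{EL} to it and to $\mu_0$ shows that $V_0$ and $V_1$ are bounded on $B_R$, and that $W*\rho=0$ a.e.\ there.

The measure $\rho$ is spherically symmetric and has zero mass. By Newton's theorem, it equals $-\Delta\phi$ for some $\phi\in L^1$ which vanishes outside $B_R$. Hence $Q(\phi,\rho)=\int\phi\,(W*\rho)\,dx=0$. The double integral converges absolutely, because $|W_\bt|*|\rho|$ is bounded on $B_R$. Since $\hat\phi=|\xi|^{-2}\hat\rho$, formula \eqref{fourier} turns $Q(\rho)=Q(\phi,\rho)=0$ into
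\[
\int|\hat\rho|^2S(|\xi|)\,d\xi=0=\int|\hat\rho|^2\,|\xi|^{-2}S(|\xi|)\,d\xi .
\]
The symbol $S$ is negative on some interval $(0,r_0)$ and positive on $(r_0,\infty)$. So $(|\xi|^{-2}-r_0^{-2})S(|\xi|)$ is negative a.e., and yet its integral against $|\hat\rho|^2$ is zero. Thus $\rho=0$.
\end{proof}

\section{Uniqueness and spherical shells for $n=3$ and $\bt>1$}\label{S:three}

In this section $n=3$ and $1<\bt<\al<2$, so that $W$ is $C^1$. Following the strategy of \cite{ShuExt}, we confine the minimizers to a ball on which the energy is convex. Thanks to Theorem \ref{T:main}, only spherically symmetric measures need to be considered. We write radial functions as functions of $r=|x|$, and use the elementary formula
\begin{equation}\label{mean}
(|\cdot|^\ga*\si_R)(r)=\frac{(r+R)^{\ga+2}-|r-R|^{\ga+2}}{2(\ga+2)\,rR}.
\end{equation}

\begin{lemma}[Confinement]\label{L:radius}
Let $\mu\in\cP_c(\R^3)$ be spherically symmetric, and let $R=\max\{|x|:x\in\spt\mu\}$. If $(W*\mu)'(R)=0$, then $R\le1$.
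\end{lemma}

\begin{proof}
For $0\le z\le1$ let $G_\ga(z):=\int|e_1-zy|^{\ga-2}(1-zy_1)\,d\si_1(y)>0$. If $R>0$, then
\[
(W*\mu)'(R)=\int\Big(R^{\al-1}G_\al\big(\tfrac{|y|}R\big)-R^{\bt-1}G_\bt\big(\tfrac{|y|}R\big)\Big)d\mu(y).
\]
Since $1-zy_1\ge0$, the map $\ga\mapsto G_\ga(z)$ is convex. Direct integration gives
\[
G_0(z)=1-\sum_{j\ge1}\frac{z^{2j}}{4j^2-1}\ \le\ 1-\frac{z^2}3=G_1(z).
\]
So $G_\ga(z)$ is non-decreasing for $\ga\ge1$, and $G_\al\ge G_\bt$. Hence $R>1$ implies $(W*\mu)'(R)>0$.
\end{proof}

\begin{lemma}[Radial convexity in the unit ball]\label{L:convex}
If $\rho\neq0$ is the difference of two spherically symmetric probability measures on $\overline{B_1}$, then $Q(\rho)>0$.
\end{lemma}

\begin{proof}
Write $\rho=-\Delta\phi$ with $\phi\in L^1$ vanishing outside $B_1$, and let $\psi(x_1):=\iint\phi\,dx_2\,dx_3$. Then $\psi$ is supported in $[-1,1]$, and it is continuous because $\psi''$ is a measure. Its Fourier transform is $\hat\psi(r)=r^{-2}\hat\rho(re_1)$. By \eqref{fourier},
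\[
Q(\rho)=4\pi\int_0^\infty|\hat\psi|^2\,\ell\,dr,\qquad\ell(r):=c_\bt r^{3-\bt}-c_\al r^{3-\al}.
\]
Put $A:=2\|\psi\|_2^2>0$ and $L:=\pi/2$. The Cauchy--Schwarz inequality gives $|\hat\psi|^2\le A$, and Plancherel's theorem gives $\int_0^\infty|\hat\psi|^2dr=AL$.

The function $\ell$ is negative up to its only positive zero, and increases afterwards. Suppose that $\int_0^L\ell\,dr>0$. Then $\ell\le\ell(L)$ on $[0,L]$ and $\ell\ge\ell(L)$ on $[L,\infty)$, so
\[
\int_0^\infty|\hat\psi|^2\ell\,dr\ge A\int_0^L\ell\,dr>0 .
\]
Now $\int_0^L\ell\,dr=L^4(\chi(\bt)-\chi(\al))$, where $\chi(\ga):=c_\ga L^{-\ga}/(4-\ga)$. It remains to check that $\chi$ is strictly decreasing on $[1,2)$. With $\Psi:=\Gamma'/\Gamma$,
\[
(\log\chi)'(\ga)=\log\frac4\pi+\frac12\Psi\Big(\frac{3+\ga}2\Big)+\frac12\Psi\Big(1-\frac\ga2\Big)+\frac1{4-\ga}.
\]
At $\ga=1$ this equals $\log\frac2\pi+\frac56+\Psi(1)<-0.19$. Since $\Psi'$ is decreasing, on $[1,2)$ we also have
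\[
(\log\chi)''\le\tfrac14\big(\Psi'(2)-\Psi'(\tfrac12)+1\big)=-\pi^2/12<0 .\qedhere
\]
\end{proof}

Let $a_\ga:=2^{\ga+1}/(\ga+2)$, the value of \eqref{mean} at $r=R=1$. The energy $\cE(\si_R)$ is least when $a_\al R^\al=a_\bt R^\bt$. Fix this radius $R$, and let $V:=W*\si_R$. Then $V$ is $C^2$ for $r>0$, and $V'(R)=0$. Moreover
\begin{equation}\label{center}
V(0)-V(R)=a_\al R^\al\big(\Theta(\al)-\Theta(\bt)\big).
\end{equation}
The next lemma shows that only the origin can violate the Euler--Lagrange inequality. Counting sign changes of Taylor coefficients is a device also used in \cite{FM}.

\begin{lemma}[The origin decides]\label{L:center}
If $V(0)\ge V(R)$, then $V\ge V(R)$ everywhere.
\end{lemma}

\begin{proof}
For $z:=(r/R)^2\le1$, expanding \eqref{mean} gives
\[
V=V(0)+\sum_{j\ge1}\big(R^\al b_j(\al)-R^\bt b_j(\bt)\big)z^j,
\]
where
\[
b_1(\ga)=\frac{\ga+1}6,\qquad\frac{b_{j+1}(\ga)}{b_j(\ga)}=\frac{(2j-1-\ga)(2j-\ga)}{(2j+2)(2j+3)} .
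\]
For $j\ge2$, both $b_j(\al)$ and $b_j(\bt)$ are negative, and $b_j(\al)/b_j(\bt)$ is strictly decreasing in $j$. So the coefficients with $j\ge2$ change sign at most once, from negative to positive. The same is then true of $d^2V/dz^2$ on $(0,1)$, as one sees on dividing by a suitable power of $z$. Thus, as a function of $z$, $V$ is strictly concave on $[0,z_0]$ and convex on $[z_0,1]$, for some $z_0\in[0,1]$.

If $z_0=1$, then $V'(R)=0$ would give $V(0)<V(R)$. Hence $z_0<1$ and $V''(R)\ge0$. Convexity gives $V\ge V(R)$ for $z\in[z_0,1]$. Concavity and the hypothesis extend this to $[0,z_0]$.

For $r\ge R$ let $Y(r):=2Rr\,(V(r)-V(R))$. Then $Y(R)=Y'(R)=0$, and \eqref{mean} gives
\[
Y''(r)=Z(r+R)-Z(r-R),\qquad Z(t):=\frac{\al+1}\al t^\al-\frac{\bt+1}\bt t^\bt .
\]
The function $Z$ is negative up to its only positive zero, and increases afterwards. Also $Z(2R)=Y''(R)=2R^2V''(R)\ge0$. Hence $Y''>0$ for $r>R$, and $Y\ge0$.
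\end{proof}

\begin{proof}[Proof of Theorem \ref{T:unique}(b)]
Every centered minimizer is spherically symmetric by Theorem \ref{T:main}. By \eqref{EL} and Lemma \ref{L:radius}, it is supported in $\overline{B_1}$. Lemma \ref{L:convex} and \eqref{midpoint} show that there is only one; call it $\mu$.

If $\mu$ is a shell, then $\mu=\si_R$, and \eqref{EL} with \eqref{center} gives \eqref{threshold}. Conversely, assume \eqref{threshold}. Then $V\ge V(R)$ everywhere by Lemma \ref{L:center}, and $R\le1$ by Lemma \ref{L:radius}. Since
\[
0\ge\cE(\mu)-\cE(\si_R)=\int\big(V-V(R)\big)\,d\mu+\frac12Q(\mu-\si_R),
\]
Lemma \ref{L:convex} forces $\mu=\si_R$.
\end{proof}

\appendix
\section{Gaussian and Fourier representations of the energy}

Fourier formulas of the following kind appear in \cite{Lopes,DLM1,ShuExt}. We need a bilinear version which allows singular kernels, and it follows quickly from \eqref{gauss}.

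\begin{proposition}[Representations of $Q$]\label{P:rep}
Let $-n<\bt<\al<2$. Let $\eta,\rho$ be finite signed measures with compact support, such that $\rho(\Rn)=0$ and
\begin{equation}\label{finite}
\iint|W_\bt(x-y)|\,d|\eta|(x)\,d|\rho|(y)<\infty .
\end{equation}
Then $Q(\eta,\rho)=\int_0^\infty q_\tau(\eta,\rho)\,m(\tau)\,d\tau/\tau$. If also $\hat\eta\,\overline{\hat\rho}\ge0$, then
\begin{equation}\label{fourier}
Q(\eta,\rho)=\int_\Rn\hat\eta\,\overline{\hat\rho}\ S(|\xi|)\,d\xi,\qquad S(r):=c_\bt r^{-n-\bt}-c_\al r^{-n-\al},
\end{equation}
where $c_\ga:=2^{\ga-1}\pi^{-n/2}\,\Gamma(\frac{n+\ga}2)/\Gamma(1-\frac\ga2)>0$. All these integrals converge absolutely. Condition \eqref{finite} holds for $\eta=\rho=\mu-\nu$ whenever $\mu,\nu\in\cP_c(\Rn)$ have finite energy.
\end{proposition}

\begin{proof}
On bounded sets $|W_\al|\le C(1+|W_\bt|)$, so \eqref{finite} also holds with $\al$ in place of $\bt$. Let $\ga\in\{\al,\bt\}$. The integrand of \eqref{gauss} has one sign for each $s$, so Fubini's theorem applies. The terms independent of $s$ vanish because $\rho(\Rn)=0$. Thus
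\[
\iint W_\ga(x-y)\,d\eta\,d\rho=-\int_0^\infty q_\tau(\eta,\rho)\,m_\ga(\tau)\frac{d\tau}\tau ,
\]
which gives the first formula. If $\hat\eta\,\overline{\hat\rho}\ge0$, insert \eqref{q} and apply Tonelli's theorem. Then \eqref{fourier} follows from
\[
\int_0^\infty(4\pi\tau)^{-n/2}e^{-r^2/4\tau}\,m_\ga(\tau)\frac{d\tau}\tau=c_\ga r^{-n-\ga}.
\]

The last claim is trivial for $\bt>0$. For $\bt\le0$, \eqref{gauss} shows that on bounded sets $|W_\bt(x-y)|$ differs by a bounded amount from $\int_1^\infty e^{-\tau s}m_\bt(\tau)\,d\tau/\tau$. By \eqref{q}, $2q_\tau(\mu,\nu)\le q_\tau(\mu)+q_\tau(\nu)$. So the mutual energy of $\mu$ and $\nu$ is finite whenever their own energies are.
\end{proof}

\end{document}
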